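\documentclass[12pt]{article}
\usepackage{fullpage,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\confdim}{\mathcal{C}\dim}
\newcommand{\eps}{\varepsilon}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bHQ}{\mathbb{H}_{\mathbb Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\begin{document}

\title{Conformal dimension of non-simple SLE:\\ bubbles and continua}
\author{Claude}
\date{Autonomous unpublished manuscript}
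\maketitle

\begin{abstract}
We study the conformal dimension of the range of chordal $\SLE_\kappa$ for $4<\kappa<8$. We show that it is equal to $1$ whenever the adjacency graph of the complementary components is connected, in particular for $4<\kappa\le\kappa_0\approx5.6158$. For these parameters this answers a question of Binder, Hakobyan and Li, who conjectured the value $1+\kappa/8$. We also show that the conformal dimension tends to $2$ as $\kappa\uparrow8$. Thus it undergoes a phase transition inside the non-simple regime.
\end{abstract}

\section{Introduction}

A homeomorphism $f$ between metric spaces is \emph{quasisymmetric} if, for some homeomorphism $\omega$ of $[0,\infty)$ and all distinct points $x,y,z$,
\[
\frac{d(f(x),f(y))}{d(f(x),f(z))}\le\omega\left(\frac{d(x,y)}{d(x,z)}\right).
\]
Pansu \cite{Pansu} defined the \emph{conformal dimension} of a space $Y$ as
\[
\confdim Y=\inf\{\dim_H f(Y): f \text{ quasisymmetric}\},
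\]
where the target of $f$ is an arbitrary metric space. It is monotone under inclusion, and it is at least $1$ if $Y$ contains a nondegenerate continuum.

For random spaces this invariant has been found in only a few cases. Rossi and Suomala \cite{RSu} showed that for fractal percolation it is smaller than the Hausdorff dimension. Binder, Hakobyan and Li \cite{BHL} proved that for the Brownian graph both dimensions are $3/2$. Miller and Tian \cite{MT1,MT2} obtained the value $2$ for the Brownian sphere and $1$ for the Brownian tree. The problem for the Schramm--Loewner evolution was posed in \cite[Conjecture 9.3]{BHL}. The conjectured answer is the Hausdorff dimension, which is $1+\kappa/8$ by \cite{RS,Bef}. We consider the non-simple phase $4<\kappa<8$, in which, to our knowledge, neither a value nor a lower bound better than $1$ was known for any $\kappa$.

Let $\gamma$ be a chordal $\SLE_\kappa$ from $0$ to $\infty$ in the upper half-plane $\bH$, and let $X$ be its range. The components of $\bH\setminus X$ are called \emph{bubbles}, and two bubbles are \emph{adjacent} if their boundaries meet. Let $\calK$ be the set of $\kappa\in(4,8)$ for which the adjacency graph is almost surely connected. Gwynne and Pfeffer \cite[Theorem 1.1]{GP} proved that $(4,\kappa_0]\subset\calK$, where $\kappa_0\approx5.6158$. Kavvadias, Miller and Schoug \cite{KMS} showed that $X$ is conformally removable for $\kappa\in\calK$. Our first result determines the conformal dimension in the same range.

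\begin{theorem}\label{A}
If $\kappa\in\calK$, and in particular if $4<\kappa\le\kappa_0$, then almost surely $\confdim X=1$.
\end{theorem}

So the conjecture of \cite{BHL} fails for these $\kappa$. However, the answer $1$ does not persist throughout the non-simple phase. Liu and Zhuang \cite{LZ} proved that for $\kappa$ near $8$ the range contains a topological Sierpi\'nski carpet. That alone gives no bound above $1$, because such carpets can have Hausdorff dimension $1$. We prove the following.

\begin{theorem}\label{B}
For every $\eps>0$ there is $\delta>0$ such that, for each $\kappa\in(8-\delta,8)$, almost surely
\[
\confdim X\ge\confdim\gamma[0,t]\ge2-\eps\qquad\text{for all }t>0.
\]
\end{theorem}

Comparing this bound with the Hausdorff dimension gives a non-embedding result.

\begin{corollary}
Let $\kappa_1<8$. If $\kappa<8$ is close enough to $8$, then almost surely no set $\gamma[0,t]$, $t>0$, embeds quasisymmetrically in the range of an $\SLE_{\kappa_1}$.
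\end{corollary}

We do not find the exact value for $\kappa\notin\calK$, and the following remains open.

\begin{question}
Is $\confdim X>1$ for every $\kappa\in(4,8)\setminus\calK$?
\end{question}

Theorem \ref{A} is related to results of Carrasco Piaggio \cite{CP2} and Kinneberg \cite{Kin}, who deduce conformal dimension one from the existence of cuts of bounded cardinality at every location and scale. For SLE no such uniform bound is available. The main step is to show that an almost sure finite cut at one scale, with no quantitative control at all, already forces a power decay of a discrete modulus (Lemma \ref{decay}). For Theorem \ref{B} we build a family of continua in $X$ which is spread almost as evenly as a family of parallel segments.

Section \ref{Background} collects the facts about SLE that we use and proves a decoupling inequality. In Section \ref{Cuts} we state a criterion, Theorem \ref{Thm1}, and derive Theorem \ref{A} from it. The criterion is proved in Section \ref{Proof1}. In Section \ref{Continua} we reduce Theorem \ref{B} to Theorem \ref{Thm2}, which is proved in Section \ref{Proof2}.

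\section{Background}\label{Background}

Distances, diameters, balls and lengths in $\bC$ refer to the maximum norm. Squares are closed and axis-parallel, with rational vertices. The side length of $S$ is $\ell(S)$, and $\lambda S$ is the concentric square of side $\lambda\ell(S)$. We call $S\subset\bH$ \emph{interior} if $\dist(S,\bR)\ge20\ell(S)$. We fix $S_0=[0,1]\times[y_0,y_0+1]$, where $y_0\ge100$ is an absolute integer constant specified in Section \ref{Proof2}.

A set is \emph{thin} if it is a countable union of compact totally disconnected sets. By the sum theorem of dimension theory, a compact subset of a thin set is totally disconnected. We write $\bHQ=\bH\cap\mathbb Q^2$.

\subsection{Space-filling SLE}

Put $\chi=\sqrt\kappa/2-2/\sqrt\kappa$. Let $h$ be a Gaussian free field (GFF) on $\bH$ with boundary values $\pi/\sqrt\kappa$ on $\bR_-$ and $-\pi/\sqrt\kappa$ on $\bR_+$. The field determines $\gamma$ and the space-filling $\SLE_\kappa$ curve $\eta$, which we parametrize by area. We use the following standard almost sure properties of this coupling, due to Miller and Sheffield \cite[Sections 1.2.3 and 4.3]{IG4}; see also \cite[Section 3.6]{GHS}. We say that an open set $W$ is \emph{filled during} a closed interval $I$ if $\eta(I)=\overline W$ and $\eta^{-1}(W)\subset\inte I$.

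\begin{itemize}
\item[(P1)] The curve $\eta$ is continuous, fills $\overline\bH$ and tends to $\infty$. It visits each $z\in\bHQ$ exactly once, at a time $\tau_z$, and these times are dense. The components of $\bH\setminus\eta[0,\tau_z]$ are the \emph{pockets} of $z$. We count $\bH$ itself as a pocket too. Each pocket $P$ is filled during an interval $I_P$.

\item[(P2)] Given $\eta|_{[0,\tau_z]}$, the restriction of $\eta$ to $I_P$ is a space-filling $\SLE_\kappa$ in $P$. Thus there is a chordal $\SLE_\kappa$ curve $\gamma_P$ in $P$, with range $X_P$, as follows. Each bubble $V$ of $\gamma_P$ is filled during an interval $I_V\subset I_P$, which starts when $\gamma_P$ cuts off $V$. The curve $\eta$ takes the same value $c_V$ at both ends of $I_V$, and $\gamma_P$ is obtained from $\eta|_{I_P}$ by skipping these intervals. We have $\gamma_\bH=\gamma$.

\item[(P3)] If $w\in\bHQ$ lies in a bubble $V$ of $\gamma_P$, then the part of $\gamma_P$ after it cuts off $V$ is $\gamma_{P'}$, where $P'$ is a pocket of $w$ and $\min I_{P'}=\max I_V$.

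\item[(P4)] Let $C_z$ be the image under $\eta$ of the closed set of times $t\ge\tau_z$ which are not interior to $I_P$ for any pocket $P$ of $z$. Then $C_z\cap\bH$ is thin, and so is $X_P\cap\partial P\cap\bH$ for each pocket $P$.

\item[(P5)] Let $U$ be a bounded open set with $\overline U\subset\bH$. Call a bounded pocket $P$ of $z$ \emph{$U$-local} if $\eta[\tau_z,\max I_P]\subset U$. The family of $U$-local pockets is determined by $h|_U$ modulo $2\pi\chi\mathbb Z$, by a rule which commutes with rational translations and dilations.
\end{itemize}

We recall why the last two properties hold. The boundary of $\eta[0,\tau_z]$ in $\bH$ consists of two flow lines of $h$ started at $z$. Away from $z$ they are locally simple curves of $\SLE_{16/\kappa}$ type. The set $C_z\cap\bH$ lies in their intersection, which contains no arc (see \cite{MW}). The curve $\gamma_P$ misses any fixed prime end of $P$ other than its endpoints, so it hits a closed nowhere dense set of prime ends. This gives (P4). The $U$-local pockets can be read off from the two flow lines stopped on leaving $U$, and these are locally determined by the field. This gives (P5); compare \cite[Lemma 2.4]{GMS}.

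By (P2), $\partial V\cap\bH\subset\eta[0,\min I_V]$. Hence
\begin{equation}\label{first}
\text{if $\eta$ first visits $x\in\bH$ at a time in $\inte I_V$, then $x\in V$.}
\end{equation}

The set $X\cap U$ is not determined by $h|_U$. We therefore work with the relatively closed set
\[
Z_U=U\setminus\bigcup\{P: P\text{ is a $U$-local pocket}\},
\]
which is. Note that $Z_{U'}\cap U\subset Z_U$ if $U\subset U'$.

\begin{lemma}\label{local}
(a) Every $U$-local pocket lies in a bubble of $\gamma$. In particular $X\cap U\subset Z_U$.

(b) If $V$ is a bubble of some $\gamma_P$ and $\overline V\subset U$, then every compact connected set $K\subset V$ lies in a $U$-local pocket. In particular $V\cap Z_U=\emptyset$.
\end{lemma}

\begin{proof}
(a) Each $z\in\bHQ$ lies in a bubble $V$ of $\gamma$. By (P3), its unbounded pocket is filled during $[\max I_V,\infty)$. Its other pockets are filled within $I_V$, so they lie in $V$.

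(b) Since $c_V\notin K$, we can choose $z$ with $\tau_z\in\inte I_V$ and $\eta[\min I_V,\tau_z]\cap K=\emptyset$. Then $K$ lies in a pocket $P'$ of $z$. This pocket misses $\partial V$, so $P'\subset V$ and $\eta[\tau_z,\max I_{P'}]\subset\overline V\subset U$.
\end{proof}

\subsection{Local events}

To an interior square $S$ we attach open sets $U(S)\Subset\widehat U(S)$ of one of two shapes:
\[
\begin{array}{lll}
\text{annular:}&U(S)=\inte(9S)\setminus3S,&\widehat U(S)=\inte(11S)\setminus2S;\\
\text{solid:}&U(S)=\inte(9S),&\widehat U(S)=\inte(11S).
\end{array}
\]
A \emph{local event} $F$ is a measurable property of distributions on $U(S_0)$ which is invariant under adding $2\pi\chi$. Let $F(S)$ be the event that $h|_{U(S)}$, moved to $U(S_0)$ by translation and dilation, has this property. Put $q(F)=\bP(F(S_0))$. The laws of the moved fields are mutually absolutely continuous, so it suffices to define $F$ up to a null set.

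The next lemma is a variant of known near-independence estimates for the GFF; compare \cite{MQ} for nested annuli and \cite{LZ} for boxes.

\begin{lemma}\label{decouple}
There are constants $C_0\ge1$ and $c_0>0$, independent of $\kappa\in(4,8)$, with the following property. If $S_1,\dots,S_N$ are interior squares, the sets $\widehat U(S_i)$ are pairwise disjoint, and $F_1,\dots,F_N$ are local events, then
\[
\bP\Big(\bigcap_{i=1}^N F_i(S_i)\Big)\le\prod_{i=1}^N C_0\,q(F_i)^{c_0}.
\]
\end{lemma}

\begin{proof}
Let $\|g\|^2=\frac1{2\pi}\int|\nabla g|^2$. By the Markov property, $h=\mathfrak m+\mathfrak h+\sum_ih_i$. Here $\mathfrak m$ is the harmonic extension of the boundary values, $h_i$ is a zero boundary GFF on $\widehat U(S_i)$, the centered field $\mathfrak h$ is harmonic on each $\widehat U(S_i)$, and all terms are independent.

Fix connected Lipschitz domains $U(S_i)\Subset U_i'\Subset\widehat U(S_i)$ and smooth cutoffs $\phi_i$, supported in $U_i'$ and equal to $1$ on $U(S_i)$. We take them to be rescaled copies of one model. Let $a_i\in2\pi\chi\mathbb Z$ be nearest to the mean of $\mathfrak m+\mathfrak h$ over $U_i'$, and put $g_i=\phi_i(\mathfrak m+\mathfrak h-a_i)$. Since $\chi\le1$ and $|\nabla\mathfrak m(z)|\le C/\operatorname{Im}z$, the Poincar\'e inequality gives
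\[
\|g_i\|^2\le C_1(1+D_i),\qquad\text{where } D_i=\frac1{2\pi}\int_{U_i'}|\nabla\mathfrak h|^2.
\]

The field $\mathfrak h$ is the standard Gaussian vector of a closed subspace of the Dirichlet space of $\bH$, and the $U_i'$ are disjoint. So $\sum_iD_i$ has the law of $\sum_k\lambda_k\xi_k^2$, with independent standard normal $\xi_k$ and $0\le\lambda_k\le1$. On $\widehat U(S_i)$ the covariance of $\mathfrak h$ is the difference of the Green functions of $\bH$ and $\widehat U(S_i)$. Its mixed second derivatives are $O(\ell(S_i)^{-2})$ on $U_i'$, so $\bE D_i\le C$. Hence $\sum\lambda_k\le CN$ and
\begin{equation}\label{expmoment}
\bE\, e^{\frac14\sum D_i}=\prod_k(1-\lambda_k/2)^{-1/2}\le e^{CN}.
\end{equation}

Given $\mathfrak h$, the events $F_i(S_i)$ are independent, and their probabilities $\pi_i$ are those of $F_i$ for the fields $h_i+g_i$. Let $p(F)$ be the probability of $F$ for the zero boundary GFF on $\widehat U(S_0)$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
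\[
\pi_i\le p(F_i)^{1/2}e^{\|g_i\|^2/2},\qquad p(F_i)\le\pi_i^{1/2}e^{\|g_i\|^2/2}.
\]
Take $s=\min\{1,1/(2C_1)\}$. The first inequality, the bound $\pi_i\le\pi_i^s$ and (\ref{expmoment}) yield $\bE\prod\pi_i\le\prod Cp(F_i)^{s/2}$. The second inequality, used for the single square $S_0$, and Jensen's inequality yield $q(F)\ge p(F)^2\,\bE e^{-\|g_1\|^2}\ge c\,p(F)^2$. The lemma follows with $c_0=s/4$.
\end{proof}

\section{Conformal dimension and finite cuts}\label{Cuts}

In this section and the next one, $U(S)$ has the annular shape. Put
\[
A(S)=7S\setminus\inte(5S),\qquad Z(S)=Z_{U(S)}.
\]
A set \emph{crosses} $A(S)$ if it is a connected subset of $A(S)$ meeting both boundary curves.

\begin{theorem}\label{Thm1}
Let $\kappa\in(4,8)$. Suppose that almost surely there is a finite set which meets every continuum in $Z(S_0)$ crossing $A(S_0)$. Then for every $p>1$ there is almost surely a metric $D$ on $\bC$, quasisymmetrically equivalent to the usual one, such that $\dim_H(X,D)\le p$.
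\end{theorem}

\begin{proposition}\label{finitecut}
The hypothesis of Theorem \ref{Thm1} holds for every $\kappa\in\calK$.
\end{proposition}

Theorem \ref{A} follows by letting $p\downarrow1$ along a sequence, since $X$ contains a nondegenerate continuum.

A local form of the connectivity of the adjacency graph, for an enlargement of $X$ and with quantitative control of the contact sets, is a main ingredient of \cite{KMS}. We need only the topological statement above, and we prove it directly.

Let $Z$ be a relatively closed subset of an open set containing $x$. We call $Z$ \emph{passable at $x$} if for every $\delta>0$ there is a neighborhood $N$ of $x$ such that any two points of $N\setminus Z$ are joined by a path in $B(x,\delta)$ which meets $Z$ in a finite set.

\subsection{Simple points of SLE}

\begin{lemma}\label{simple}
Let $\kappa\in\calK$. Almost surely $X$ is passable at every $x\in\bH$ which $\gamma$ visits exactly once.
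\end{lemma}

\begin{proof}
We use forward and backward stopping times, as in \cite[Corollary 1.2]{GP}. Let $B\subset\bH$ be a closed disk with rational center and radius, and let $\sigma,\sigma'$ be the first and last times at which $\gamma$ is in $B$. Apply the domain Markov property and reversibility \cite{IG3}. On the event $\sigma<\sigma'$, and given $\gamma|_{[0,\sigma]}$ and $\gamma|_{[\sigma',\infty)}$, the curve $\gamma|_{[\sigma,\sigma']}$ is an $\SLE_\kappa$ in a component $\Omega$ of the complement of the other two pieces. If $\gamma$ meets $\inte B$, then $\inte B\subset\Omega$.

The components of $\Omega\setminus\gamma[\sigma,\sigma']$ are bubbles of $\gamma$. The conformal map $\bH\to\Omega$ extends continuously to the boundary, and in $\bH$ a common boundary point of two bubbles lies on the curve. Since $\kappa\in\calK$, the following holds almost surely for all such $B$ whose interior meets $X$:
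\begin{equation}\label{chain}
\begin{array}{c}
\text{any two bubbles meeting $\inte B$ are the ends of a chain $V_0,\dots,V_m$}\\
\text{of bubbles with points }p_i\in\partial V_{i-1}\cap\partial V_i\cap\gamma[\sigma,\sigma'].
\end{array}
\end{equation}

Fix $x$ visited once and $\delta>0$. We claim that for some $\rho>0$ and every bubble $V$, any two points of $\overline V\cap B(x,\rho)$ are joined by a path in $B(x,\delta)$ which lies in $V$ apart from its endpoints.

The set $Y=X\cup\bR\cup\{\infty\}$ is a locally connected continuum in the sphere. So the Riemann map $\phi_V$ of each bubble is continuous on the closed disk, and only finitely many bubbles meeting $B(x,\delta/2)$ have diameter at least $\delta/2$ (see \cite{Wh}). Only these bubbles need attention. Since $x$ is visited once, $Y\setminus\{x\}$ is connected. Therefore $\phi_V^{-1}(x)$ contains at most one point. As $\rho\to0$, the set $\phi_V^{-1}(B(x,\rho))$ shrinks to this point or becomes empty. The images of segments joining points of this set are the required paths.

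Finally, choose $B$ with $x\in\inte B$ so small that $B\cup\gamma[\sigma,\sigma']\subset B(x,\rho)$. This is possible because $x$ is visited once. By (\ref{chain}) and the claim, any two points of $\inte B\setminus X$ are joined by a path in $B(x,\delta)$ which meets $X$ only at the points $p_i$.
\end{proof}

By (P2) and conformal invariance, the lemma holds for every $\gamma_P$ at the points of $P$.

\subsection{The set $Z_U$}

Let $E$ be the union of all the sets $C_z\cap\bH$ and $X_P\cap\partial P\cap\bH$. It is thin by (P4).

\begin{lemma}\label{locallySLE}
Almost surely, for every $x\in Z_U\setminus E$ there is a pocket $P\ni x$ such that $\gamma_P$ visits $x$ exactly once and $Z_U\subset X_P$ in a neighborhood of $x$.
\end{lemma}

\begin{proof}
Call a bubble $V$ of any $\gamma_P$ \emph{small} if $\overline V\subset U$.

\emph{Step 1.} By (P3), $c_V\in C_w$ for every $w\in V\cap\bHQ$. So the points $c_V\in\bH$ belong to $E$. The multiple points of $\gamma_P$ in $\bH$ belong to $E$ as well. Indeed, suppose that $\gamma_P$ visits $x$ twice, and choose $w\in\bHQ$ in a bubble cut off between the two visits. With $P'$ as in (P3), we have $x\in X_{P'}$ and $x\in\eta[0,\tau_w]$. Hence $x\in X_{P'}\cap\partial P'$.

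\emph{Step 2.} Let $\eta(t)=x\in U\setminus E$, and suppose that $t\notin\inte I_V$ for every small $V$. We claim that $t$ is the first visit of $\eta$ to $x$, and that $x\in P\cap X_P$ for some pocket $P$.

Choose $w_n\in\bHQ$ with $\tau_{w_n}$ increasing strictly to $t$. Since $x\notin C_{w_n}$, we have $t\in\inte I_{P_n}$ for a pocket $P_n$ of $w_n$. Suppose that, for all large $n$, the time $t$ is interior to $I_{V_n}$ for a bubble $V_n$ of $\gamma_{P_n}$. Then $\tau_{w_n}\le\min I_{V_n}<t$, so $c_{V_n}\to x$. As $V_n$ is not small, there is $\eps>0$ with $\max I_{V_n}>t+\eps$ for all large $n$. Choose $w$ with $\tau_w\in(t,t+\eps)$. By (\ref{first}), $w\in V_n$, and so $c_{V_n}\in C_w$. Since $C_w$ is closed, $x\in C_w$, which is a contradiction.

Thus $x\in X_{P_n}$ for infinitely many $n$. For these $n$ we have $x\in P_n$, because $x\notin E$. Hence $x\notin\eta[0,\tau_{w_n}]$, and the claim follows.

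\emph{Step 3.} By (\ref{first}) and Lemma \ref{local}(b), the first visit to a point of $Z_U$ is never interior to $I_V$ with $V$ small. So Step 2 applies to $x\in Z_U\setminus E$ and its first visit $t$, and gives a pocket $P$. By Step 1, $\gamma_P$ visits $x$ only once.

Suppose that there are points $y_n\in Z_U\setminus X_P$ tending to $x$. Along a subsequence their first visits $t_n$ converge to a time $t'$ with $\eta(t')=x$. This time is not interior to $I_V$ for any small $V$, so $t'=t$ by Step 2. For large $n$ the point $y_n$ lies in a bubble $V_n$ of $\gamma_P$. This bubble is not small, and $t_n\in I_{V_n}$.

If infinitely many of the $V_n$ were distinct, their intervals would shrink to $t$ and they would be small. So $V_n=V$ along a subsequence, and $t\in I_V$. Then $x\in\overline V\cap X_P\subset\partial V$, so $x$ is visited by time $\min I_V$. Therefore $t=\min I_V$ and $x=c_V\in E$, which is a contradiction.
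\end{proof}

\subsection{Proof of Proposition \ref{finitecut}}

Write $U=U(S_0)$, $Z=Z(S_0)$ and $A=A(S_0)$. The set $E$ contains no disk and each $X_P$ is nowhere dense. So $Z$ is nowhere dense by Lemma \ref{locallySLE}. By Lemmas \ref{simple} and \ref{locallySLE}, $Z$ is passable at every point of $U\setminus E$. Here an endpoint in $X_P\setminus Z$ is first moved off $X_P$ along a short segment missing $Z$.

Let $G$ be the set of points of $U$ which lie in an open ball $N\subset U$, of diameter less than $1/100$, such that any two points of $N\setminus Z$ are joined by a path of diameter less than $1/100$ meeting $Z$ in a finite set. Then $G$ is open and $U\setminus G\subset E$.

Let $A'$ be the closed middle third of the annulus $A$. The compact set $A'\setminus G$ is totally disconnected. So there is a loop in $A'\cap G$ which winds once around $S_0$. Divide it into finitely many arcs, each contained in a ball $N$ as above. Move the division points slightly so that they miss $Z$, and replace each arc by a path as in the definition of $G$. The new loop lies in $\inte A$, winds once around $S_0$, and meets $Z$ in a finite set. Every continuum in $Z$ which crosses $A$ meets this loop, and hence meets that finite set. \qed

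\section{Proof of Theorem \ref{Thm1}}\label{Proof1}

Fix $p\in(1,2)$, and fix $q\in(0,1)$ with
\begin{equation}\label{q}
C_0q^{c_0}\le e^{-5000}.
\end{equation}
Let $S$ be an interior dyadic square and $n\ge2$. Consider the dyadic squares $u\subset A(S)$ of side $2^{-n}\ell(S)$; they satisfy $7u\subset U(S)$. An \emph{$n$-crossing of $S$} is a family $\Gamma$ of such squares whose union crosses $A(S)$, with $7u\cap Z(S)\ne\emptyset$ for every $u\in\Gamma$. Define the discrete modulus
\[
M_n(S)=\min\Big\{\sum_u\sigma(u)^p:\ \sigma\ge0,\ \sum_{u\in\Gamma}\sigma(u)\ge1\text{ for every $n$-crossing }\Gamma\Big\}.
\]
A minimizer takes values in $[0,1]$, so $M_n(S)\le24\cdot4^n$. By (P5), the condition $M_n(S)>a$ is a local event. We will use twice the following observation. If a finite family of dyadic squares of side $2^{-n}\ell(S)$ has a connected union which meets both $5S$ and $\bC\setminus7S$, then the union of some subfamily crosses $A(S)$.

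The theorem rests on two lemmas.

\begin{lemma}[Decay of modulus]\label{decay}
Under the hypothesis of Theorem \ref{Thm1}, there are $\beta>0$ and $C_*<\infty$ such that
\[
\bP\big(M_n(S_0)>C_*2^{-\beta n}\big)\le q\qquad\text{for all }n\ge2.
\]
\end{lemma}

The second lemma is a version of the construction of metrics from weights in \cite{KL,CP1}.

\begin{lemma}[Construction of the metric]\label{metric}
Let $b\ge2$ and $r_j=b^{-j}$. Suppose that functions $t_j:\bC\to[1/b,b/2]$, $j\ge1$, satisfy
\begin{itemize}
\item[(i)] $|\log t_j(x)-\log t_j(y)|\le10^{-3}|x-y|/r_j$ for all $x,y$;
\item[(ii)] $\int_\alpha t_j\,ds\ge4r_{j-1}$ for every $x$ and every rectifiable path $\alpha$ in $\overline B(x,r_{j-1})$ from $x$ to the boundary of this ball.
\end{itemize}
Put $\pi_j=r_jt_1\cdots t_j$, so that $\pi_0=1$. Then there is a metric $D$ on $\bC$, quasisymmetrically equivalent to the usual one, such that $D(x,y)\le\pi_j(x)$ whenever $|x-y|\le r_j$.
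\end{lemma}

We first deduce the theorem from these lemmas.

\subsection{The weights}

Let $n$ be large, depending only on $p,\beta,C_*$. Let $L$ be the power of $2$ with $n^2\le L<2n^2$, and put $b=2^nL^2$ and $r_j=b^{-j}$. The dyadic squares in $\bC$ of sides
\[
r_j,\qquad r_j/L,\qquad 2^{-n}r_j/L=Lr_{j+1}
\]
are called \emph{$j$-squares}, \emph{$j$-blocks} and \emph{$j$-cells}, respectively.

A block $S$ is \emph{good} if it is interior and $M_n(S)\le C_*2^{-\beta n}$, and \emph{bad} otherwise. For a good block let $\sigma_S$ be a minimizer, extended by zero. A $j$-square $Q$ is \emph{obstructed} if $5Q$ contains a family of bad $j$-blocks whose union is connected and has diameter at least $r_j$. It is \emph{clean} if no $j$-square contained in $5Q$ is obstructed.

Fix $j\ge0$ and let $u$ be a $j$-cell. If $7u\cap X=\emptyset$, put $\sigma(u)=1$. Otherwise let $\sigma(u)$ be the maximum of $\sigma_S(u)$ over all good $j$-blocks $S$, or $0$ if there are none. Let $e(u)=1$ if $u\subset3Q$ for some obstructed $j$-square $Q$, and $e(u)=0$ otherwise. Define
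\begin{align*}
\tau(u)&=\max\{1/b,\ 64\,\sigma(u)\,b/L,\ 4e(u)\},\\
t_{j+1}(x)&=\sup_u\ \tau(u)\exp\big(-10^{-3}\dist(x,3u)/r_{j+1}\big).
\end{align*}
Then $1/b\le t_{j+1}\le b/2$, and (i) holds. If $x\notin5u$, the exponential factor is at most $e^{-L/1000}\le b^{-2}$. Hence
\begin{equation}\label{tlocal}
t_{j+1}(x)\le\max\{\tau(u):x\in5u\}.
\end{equation}

We check (ii). Let $\alpha$ start at a point of the $j$-square $Q$, so that $\alpha\subset3Q$ and $\diam\alpha\ge r_j$. If $Q$ is obstructed, then $t_{j+1}\ge4$ on $\alpha$ and we are done. Otherwise $\alpha$ meets a good $j$-block $S$, and it leaves $7S$. Let $\Gamma$ be the family of $j$-cells meeting $\alpha$. Either some $u\in\Gamma$ has $7u\cap X=\emptyset$, or $\Gamma$ contains an $n$-crossing of $S$ by Lemma \ref{local}(a). In both cases $\sum_\Gamma\sigma(u)\ge1$. For $u\in\Gamma$, the part of $\alpha$ in $3u$ has length at least $Lr_{j+1}$. No point lies in more than $16$ of the squares $3u$. Therefore
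\[
\int_\alpha t_{j+1}\,ds\ge\frac1{16}\sum_{u\in\Gamma}\frac{64\,\sigma(u)\,b}{L}\,Lr_{j+1}\ge4r_j.
\]

Let $D$ be the metric given by Lemma \ref{metric}. For a $j$-square $Q$ with $j\ge1$, put $w(Q)=\sup_Qt_j/b\le1/2$. If $Q_0\supset Q_1\supset\dots\supset Q_J$ are nested squares of generations $0,\dots,J$, then
\begin{equation}\label{diam}
\diam_DQ_J\le w(Q_1)\cdots w(Q_J).
\end{equation}

Put $\nu=\frac12\min\{\beta,p-1\}$. We claim that for every $j$-square $Q$, summing over the $(j+1)$-squares $Q'\subset Q$ which meet $X$,
\begin{equation}\label{children}
\sum_{Q'}w(Q')^p\le
\begin{cases}b^{-\nu}&\text{if $Q$ is clean},\\ b^2&\text{in all cases}.\end{cases}
\end{equation}
The second bound is trivial. Suppose that $Q$ is clean. By (\ref{tlocal}), $w(Q')$ is controlled by the cells $u$ for which $5u$ meets $Q'$. Such a cell lies in $3Q$, has $e(u)=0$, and satisfies $7u\cap X\ne\emptyset$. Each cell affects at most $49L^2$ squares $Q'$, and at most $25L^2$ blocks contribute to these cells. So the sum is at most
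\[
b^{2-2p}+49L^2\cdot25L^2\cdot C_*2^{-\beta n}.
\]
This is less than $b^{-\nu}$ for large $n$, because $L<2n^2$.

\subsection{Most ancestors are clean}

Put $\theta=\nu/(2\nu+4)$ and fix a compact set $H\subset\bH$. We show that almost surely, for all large $J$, each $J$-square $Q_J$ meeting $H$ has at most $\theta J$ ancestors $Q_0,\dots,Q_{J-1}$ which are not clean.

Choose $j_0$ so that, for $j\ge j_0$, all $j$-blocks within distance $10r_j$ of $H$ are interior. Fix $Q_J$ and a set $\mathcal J\subset\{j_0,\dots,J-1\}$. If $Q_j$ is not clean, then $9Q_j$ contains a sequence of $L$ distinct bad $j$-blocks, each meeting the next. There are at most $81L^28^L$ possible sequences.

From such a sequence discard the blocks $S$ for which $11S$ meets $11Q_{j+1}$. There are at most $169$ of them. Each square $11S$ meets at most $529$ squares of the same kind. So among the remaining blocks we can select, by a fixed rule, at least $L/1000$ for which the squares $11S$ are pairwise disjoint. A block $S$ selected at a generation $j'>j$ has $11S\subset11Q_{j'}\subset11Q_{j+1}$. Thus the squares $11S$ are pairwise disjoint over all the generations in $\mathcal J$. By Lemmas \ref{decouple} and \ref{decay} and by (\ref{q}),
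\[
\bP(\text{no $Q_j$ with $j\in\mathcal J$ is clean})\le\big(81L^28^Le^{-5L}\big)^{|\mathcal J|}\le e^{-L|\mathcal J|}.
\]
For $J\ge2j_0/\theta$, the probability that the assertion fails at generation $J$ is therefore at most $C_H\,b^{2J}2^Je^{-L\theta J/2}$. Since $L\ge n^2$ and $\log b=O(n)$, this is summable in $J$ when $n$ is large. The Borel--Cantelli lemma proves the assertion.

\subsection{The dimension of $X$}

Define $\widetilde w(Q')=b^\nu w(Q')^p$ if the parent of $Q'$ is clean, and $\widetilde w(Q')=b^{-2}w(Q')^p$ otherwise. By (\ref{children}), the sum of $\widetilde w$ over those children of a square which meet $X$ is at most $1$. Together with (\ref{diam}) and the previous subsection, this gives for large $J$
\[
\sum_{Q_J\cap X\cap H\ne\emptyset}(\diam_DQ_J)^p\le C_H\,b^{-\nu(1-\theta)J+2\theta J}=C_H\,b^{-\nu J/2}.
\]
Exhausting $\bH$ by compact sets, we obtain $\dim_H(X\cap\bH,D)\le p$.

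It remains to treat $X\cap\bR$. Suppose that a $(j+1)$-square $Q'$ meets this set, and that $u$ is a $j$-cell for which $5u$ meets $Q'$. Then $7u$ meets $X\cap\bR$. So $u$ does not lie in $A(S)$ for any interior $j$-block $S$, and $\sigma(u)=0$. By (\ref{tlocal}), $w(Q')\le4/b$. Hence each bounded part of $X\cap\bR$ is covered by $O(b^J)$ sets of $D$-diameter at most $(4/b)^J$. Since $b(4/b)^p<1$ for large $n$, its dimension is at most $p$. This proves Theorem \ref{Thm1}, assuming the two lemmas. \qed

\subsection{Proof of Lemma \ref{decay}}

Write $A=A(S_0)$. Let $G(N,k,m)$ be the event that there is a family $\mathcal T$ of at most $N$ dyadic squares of side $2^{-k}$ in $A$ with the following property: for every $n\ge m$, the union of every $n$-crossing of $S_0$ meets $3T$ for some $T\in\mathcal T$.

Suppose that a set of $N$ points of $A$ meets all continua in $Z(S_0)$ which cross $A$. Given $k$, choose one square $T$ containing each of these points. If there were $n$-crossings missing all the squares $3T$ for arbitrarily large $n$, a Hausdorff limit of their unions would be a continuum in $Z(S_0)$ which crosses $A$ and misses the $N$ points. So $G(N,k,m)$ holds for all large $m$. By the hypothesis of Theorem \ref{Thm1}, we can therefore fix $N$ such that
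\[
\lim_{m\to\infty}\bP(G(N,k,m))\ge1-q/4\qquad\text{for every }k.
\]
Next choose an integer $\Lambda\ge1$, and then $m\ge8\Lambda+2$, so that
\[
N\Lambda^{1-p}\le\tfrac12,\qquad24\cdot2^{-\Lambda}\le q/2,\qquad\bP(G(N,8\Lambda,m))\ge1-q/2.
\]
Put $\beta=1/(8\Lambda)$ and $a_n=C_*2^{-\beta n}$, where $C_*$ is so large that $a_n\ge24\cdot4^n$ for $n<m$. We prove by induction that $\bP(M_n(S_0)>a_n)\le q$. This is trivial for $n<m$, so let $n\ge m$.

For a dyadic square $T\subset A$ of side $2^{-8\Lambda}$ and $1\le i\le2\Lambda$, let $T_i\supset T$ be the dyadic square of side $2^{-4i}$. Since $11T_{i+1}\subset2T_i$, the sets $\widehat U(T_i)$ are pairwise disjoint. They lie in $U(S_0)$. Say that $T_i$ \emph{fails} if $M_{n-4i}(T_i)>a_{n-4i}$. This is a local event $F$, and $q(F)\le q$ by the induction hypothesis. By Lemma \ref{decouple} and (\ref{q}), the probability that some $T$ has at least $\Lambda$ failing squares $T_i$ is at most
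\[
24\cdot2^{16\Lambda}\cdot2^{2\Lambda}\,(C_0q^{c_0})^\Lambda\le24\cdot2^{-\Lambda}\le q/2.
\]
So with probability at least $1-q$ the event $G(N,8\Lambda,m)$ holds, and every $T$ has at least $\Lambda$ squares $T_i$ which do not fail. Assume this.

For each $T\in\mathcal T$ choose $\Lambda$ squares $T_i$ which do not fail, and let $\sigma_T$ be the average of minimizers for the corresponding moduli $M_{n-4i}(T_i)$. All these minimizers are functions on squares of side $2^{-n}$, and their supports are disjoint. Hence
\[
\sum_u\sigma_T(u)^p\le\Lambda^{1-p}a_{n-8\Lambda}.
\]
Let $\Gamma$ be an $n$-crossing of $S_0$. Its union meets $3T$ for some $T\in\mathcal T$. It then meets $5T_i$ for every $i$, and it leaves $7T_i$ because its diameter is at least $1$. Since $Z(S_0)\cap U(T_i)\subset Z(T_i)$, the family $\Gamma$ contains an $(n-4i)$-crossing of each $T_i$. Thus $\sum_\Gamma\sigma_T\ge1$. It follows that $\max_{T\in\mathcal T}\sigma_T$ is admissible for $M_n(S_0)$, and
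\[
M_n(S_0)\le N\Lambda^{1-p}a_{n-8\Lambda}\le\tfrac12a_{n-8\Lambda}=a_n.
\]
This completes the induction. \qed

\subsection{Proof of Lemma \ref{metric}}

Let $\rho_j=t_1\cdots t_j$, and let $d_j$ be the length metric with density $\rho_j$. By (i), the values of $\rho_j$ at two points at distance at most $300r_j$ differ by a factor of at most $2$. Also
\begin{equation}\label{ratio}
b^{-2}\le\pi_{j+1}/\pi_j\le1/2.
\end{equation}
We first show that
\begin{equation}\label{compare}
d_{j+1}(y',y)\ge d_j(y',y)-2\pi_j(y).
\end{equation}
Cut a path from $y'$ to $y$ at successive points $y_0=y',y_1,y_2,\dots$, where $y_{i+1}$ is the first point after $y_i$ at distance $r_j$ from it. By (ii), the piece from $y_i$ to $y_{i+1}$ has $\rho_{j+1}$-length at least $2\pi_j(y_i)$, and $2\pi_j(y_i)\ge d_j(y_i,y_{i+1})$. The last cut point is within $r_j$ of $y$, so its $d_j$-distance to $y$ is at most $2\pi_j(y)$. This proves (\ref{compare}).

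Let $\mathcal F$ be the class of functions $f:\bC\to\bR$ such that $|f(y)-f(y')|\le\pi_j(y)$ whenever $j\ge0$ and $|y-y'|\le r_j$. Define
\[
D(x,y)=\sup_{f\in\mathcal F}|f(x)-f(y)|.
\]
This is a pseudometric. It satisfies the stated upper bound, and $D(x,y)\le|x-y|+1$.

For a lower bound fix $x$ and $m\ge0$. Put $f_m=d_m(x,\cdot)$ and
\[
f_{j+1}(y)=\inf_{y'}\big(f_j(y')+d_{j+1}(y',y)\big),\qquad j\ge m.
\]
Each $f_j$ is $1$-Lipschitz for $d_j$, so (\ref{compare}) gives $f_j-2\pi_j\le f_{j+1}\le f_j$. By (\ref{ratio}), the limit $f$ satisfies $f_j-4\pi_j\le f\le f_j$. Consequently
\[
|f(y)-f(y')|\le10\pi_j(y)\qquad\text{if }j\ge m\text{ and }|y-y'|\le r_j.
\]
Taking $m=0$, we get $f/10\in\mathcal F$ and $D(x,y)\ge(|x-y|-4)/10$.

For general $m$ we have $f(x)\le0$, while $f\ge50\pi_m(x)-8\pi_m(x)$ on the boundary of $B=\overline B(x,100r_m)$. Define $g=\min\{\max\{f,0\},\pi_m(x)\}$ on $B$, and $g=\pi_m(x)$ outside $B$. We check that $g/20\in\mathcal F$. For $j\ge m$ this follows from the bound on $f$; if only one of $y,y'$ is in $B$, replace the other by a point of $[y,y']\cap\partial B$. For $j<m$, the difference $|g(y)-g(y')|$ vanishes unless $|y-x|\le101r_j$, and in that case it is at most $\pi_m(x)\le2\pi_j(y)$. Therefore $D(x,y)\ge\pi_m(x)/20$ whenever $|x-y|\ge100r_m$.

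These bounds and (\ref{ratio}) show that, with constants depending only on $b$,
\[
D(x,y)\asymp\pi_j(x)\ \text{ if }r_{j+1}<|x-y|\le r_j,\qquad D(x,y)\asymp|x-y|\ \text{ if }|x-y|>1.
\]
So $D$ is a metric. By (\ref{ratio}), there are $C\ge1$ and $a\in(0,1)$ such that $D(x,y)/D(x,z)\le C\max\{\lambda^a,\lambda^{1/a}\}$, where $\lambda=|x-y|/|x-z|$. \qed

\section{Families of continua and conformal dimension}\label{Continua}

Lower bounds for conformal dimension come from large families of sets, each of which stays at least one-dimensional under every quasisymmetric map. Pansu \cite{Pansu}, Bourdon \cite{Bou} and Tyson \cite{Ty} used curves. Hakobyan \cite{Hak} replaced them by arbitrary sets of conformal dimension at least $1$, measuring the size of the family by Fuglede's modulus. We need the following version of this length--area argument, which is essentially the lemma of Pansu and Bourdon.

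\begin{lemma}\label{lengtharea}
Let $b\ge2$ be an integer, $0<s<1$, and $Y\subset S_0$ a compact set. Suppose that $\mu$ is a probability measure on the continua $K\subset Y$ of diameter $1$, and that
\[
\mu\{K:K\cap Q\ne\emptyset\}\le C\ell(Q)^s
\]
for every $b$-adic square $Q\subset S_0$. Then $\confdim Y\ge2/(2-s)$.
\end{lemma}

\begin{proof}
Replacing $Y$ by the closure of the union of these continua, we may assume that $Y$ has no isolated points. Let $f$ be a quasisymmetric map on $Y$, let $p=2/(2-s)$, and let $\{W_i\}$ be a finite cover of $f(Y)$ by nonempty open sets. Put $d_i=\diam f^{-1}(W_i)>0$.

Cover $f^{-1}(W_i)$ by the $b$-adic subsquares of $S_0$ which meet it and have side in $(d_i/b,d_i]$. There are at most $(b+2)^2$ of them. By quasisymmetry, each satisfies $\diam f(Q\cap Y)\le C\diam W_i$; see \cite[Proposition 10.8]{He}. Let $\mathcal Q$ be the family of maximal squares among all those obtained. It covers $Y$, and $\sum_{\mathcal Q}\ell(Q)^2\le1$.

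For each continuum $K$ as above, $f(K)$ is connected and has diameter at least a constant $c>0$. Therefore
\[
c\le\sum_{Q\in\mathcal Q,\ Q\cap K\ne\emptyset}\diam f(Q\cap Y).
\]
Integrate with respect to $\mu$ and apply H\"older's inequality with exponents $2/s$ and $p$:
\[
c\le C\sum_{\mathcal Q}\ell(Q)^s\diam f(Q\cap Y)\le C\Big(\sum_{\mathcal Q}\ell(Q)^2\Big)^{s/2}\Big(\sum_i(\diam W_i)^p\Big)^{1/p}.
\]
The constants do not depend on the cover, so $\dim_Hf(Y)\ge p$.
\end{proof}

\begin{theorem}\label{Thm2}
For every integer $b\ge48$ there is $\delta>0$ such that the following holds for $\kappa\in(8-\delta,8)$. On an event of probability at least $1/2$, determined by $h$, there is a probability measure $\mu$ on the continua $K\subset X\cap S_0$ of diameter $1$ such that
\[
\mu\{K:K\cap Q\ne\emptyset\}\le9\,(12/b)^j
\]
for every $b$-adic square $Q\subset S_0$ of side $b^{-j}$.
\end{theorem}

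\begin{proof}[Proof of Theorem \ref{B}]
Choose $b\ge48$ so that $s=1-\log12/\log b$ satisfies $2/(2-s)\ge2-\eps$, and take $\delta$ from Theorem \ref{Thm2}. On the event in that theorem, Lemma \ref{lengtharea} gives $\confdim(X\cap S_0)\ge2-\eps$.

The map $h\mapsto h(\cdot/2)$ preserves the law of $h$. It is mixing, because $h$ is Gaussian and the Dirichlet inner product of $g_1(2^k\cdot)$ and $g_2$ tends to $0$ for all $g_1,g_2$ in the Dirichlet space. By the ergodic theorem, almost surely $\confdim(X\cap2^{-k}S_0)\ge2-\eps$ for infinitely many $k\ge0$. For each $t>0$ the closed set $\gamma[t,\infty)$ does not contain $0$. Hence $X\cap2^{-k}S_0\subset\gamma[0,t]$ for all large $k$.
\end{proof}

\section{Proof of Theorem \ref{Thm2}}\label{Proof2}

We use the following result of Liu and Zhuang \cite[Lemma 4.6]{LZ}.

\begin{lemma}\label{LZ}
Let $\rho>0$, and consider a chordal $\SLE_\kappa$ in $(-1,1)^2$ from $-i$ to $i$. With probability tending to $1$ as $\kappa\uparrow8$, all its bubbles which meet $(-3/4,3/4)^2$ have diameter less than $\rho$.
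\end{lemma}

Map $(-1,1)^2$ conformally onto $\bH$ so that $-i,0,i$ go to $0,iy_0,\infty$. We choose $y_0$ so large that the image of $(-3/4,3/4)^2$ contains $9S_0$. Then, for fixed $b$,
\[
\eps_\kappa:=\bP(\text{some bubble of $\gamma$ of diameter greater than $1/b$ meets $9S_0$})\longrightarrow0\quad\text{as }\kappa\uparrow8.
\]

In this section $U(S)$ has the solid shape, and all squares are $b$-adic subsquares of $S_0$. Call $S$ \emph{pierced} if some $U(S)$-local pocket has diameter greater than $\ell(S)/b$. This is a local event $F$, and $q(F)\le\eps_\kappa$ by Lemma \ref{local}(a).

We now adapt the argument of Chayes, Chayes and Durrett \cite{CCD} for fractal percolation, which was first applied to SLE in \cite{LZ}. A square is \emph{$0$-faulty} if it is pierced. It is \emph{$(k+1)$-faulty} if it is pierced, or if it has two $k$-faulty children $S',S''$ with $11S'\cap11S''=\emptyset$. A $k$-faulty square is also $(k+1)$-faulty. A square is \emph{sound} if it is not $k$-faulty for any $k$.

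\begin{lemma}\label{sound}
If $\kappa$ is close enough to $8$, depending on $b$, then $S_0$ is sound with probability at least $3/4$.
\end{lemma}

\begin{lemma}\label{family}
If $S_0$ is sound and no bubble of diameter greater than $1$ meets $S_0$, then a measure $\mu$ as in Theorem \ref{Thm2} exists.
\end{lemma}

The theorem follows from these two lemmas, since $\eps_\kappa\le1/4$ for $\kappa$ close to $8$.

\subsection{Proof of Lemma \ref{sound}}

If $S_0$ is not sound, it is the root of a finite tree of squares in which every leaf is pierced, and every other vertex has exactly two children $S',S''$, with $11S'\cap11S''=\emptyset$. A child $S'$ of $S$ satisfies $11S'\subset11S$. So the squares $11S$, as $S$ runs over the leaves, are pairwise disjoint. There are at most $(4b^4)^N$ possible trees with $N$ leaves. By Lemma \ref{decouple}, whose constants do not depend on $\kappa$,
\[
\bP(S_0\text{ is not sound})\le\sum_{N\ge1}\big(4b^4C_0\eps_\kappa^{c_0}\big)^N.
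\]
This tends to $0$ as $\kappa\uparrow8$. \qed

\subsection{Proof of Lemma \ref{family}}

We first show that if $S_0\supset S_1\supset\cdots$ are sound squares with $\ell(S_j)=b^{-j}$, then their common point $x$ lies in $X$. Otherwise $x$ lies in a bubble $V$ of $\gamma$, and $b^{-j-1}<\diam V\le b^{-j}$ for some $j\ge0$. Then $\overline V\subset3S_j\subset U(S_j)$. The domain $V$ contains a compact connected set of diameter greater than $b^{-j-1}$. By Lemma \ref{local}(b), $S_j$ is pierced, which is a contradiction.

The children of a square form $b$ rows and $b$ columns. Call a row or column \emph{clear} if all its squares are sound. If $S$ is sound, then any two of its children $S',S''$ which are not sound satisfy $11S'\cap11S''\ne\emptyset$. So at most $12$ rows and at most $12$ columns of $S$ are not clear.

With the field fixed, we construct random families $\mathcal S_j$ of sound squares of side $b^{-j}$. Start with $\mathcal S_0=\{S_0\}$. Given $\mathcal S_j$, make the following choices uniformly and independently.
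\begin{itemize}
\item In each $S\in\mathcal S_j$, select one clear row and one clear column.
\item For each two squares of $\mathcal S_j$ with a common vertical side, choose a row index which is clear in both, and select that row in both.
\item For each two squares of $\mathcal S_j$ with a common horizontal side, do the same with a column index.
\end{itemize}
Let $\mathcal S_{j+1}$ consist of the children in the selected rows and columns.

Inside a square, every selected row meets every selected column. By induction, each $\mathcal S_j$ is therefore connected through common sides, and it touches both vertical sides of $S_0$. So
\[
K=\bigcap_{j\ge0}\ \bigcup_{S\in\mathcal S_j}S
\]
is a continuum of diameter $1$. By K\"onig's lemma, each point of $K$ lies in a nested sequence of squares $S_j\in\mathcal S_j$. Hence $K\subset X$.

At most six choices affect a given square of $\mathcal S_j$, and each is uniform among at least $b-24$ indices. So a given child of that square belongs to $\mathcal S_{j+1}$ with conditional probability at most $6/(b-24)\le12/b$. Thus any square of side $b^{-j}$ belongs to $\mathcal S_j$ with probability at most $(12/b)^j$. If $K$ meets a square $Q$ of side $b^{-j}$, then $Q$ or one of its eight neighbors belongs to $\mathcal S_j$. The law of $K$ is therefore the required measure $\mu$. \qed

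\begin{thebibliography}{99}
\small
\bibitem{Bef} V. Beffara, The dimension of the SLE curves, \emph{Ann. Probab.} 36 (2008).
\bibitem{BHL} I. Binder, H. Hakobyan and W.-B. Li, Conformal dimension of the Brownian graph, \emph{Duke Math. J.} 174 (2025); arXiv:2309.02350.
\bibitem{Bou} M. Bourdon, Au bord de certains poly\`edres hyperboliques, \emph{Ann. Inst. Fourier} 45 (1995).
\bibitem{CP1} M. Carrasco Piaggio, On the conformal gauge of a compact metric space, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).
\bibitem{CP2} M. Carrasco Piaggio, Conformal dimension and canonical splittings of hyperbolic groups, \emph{Geom. Funct. Anal.} 24 (2014).
\bibitem{CCD} J. T. Chayes, L. Chayes and R. Durrett, Connectivity properties of Mandelbrot's percolation process, \emph{Probab. Theory Related Fields} 77 (1988).
\bibitem{GHS} E. Gwynne, N. Holden and X. Sun, Mating of trees for random planar maps and Liouville quantum gravity: a survey, arXiv:1910.04713.
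\bibitem{GMS} E. Gwynne, J. Miller and S. Sheffield, Harmonic functions on mated-CRT maps, \emph{Electron. J. Probab.} 24 (2019).
\bibitem{GP} E. Gwynne and J. Pfeffer, Connectivity properties of the adjacency graph of $\SLE_\kappa$ bubbles for $\kappa\in(4,8)$, \emph{Ann. Probab.} 48 (2020).
\bibitem{Hak} H. Hakobyan, Conformal dimension: Cantor sets and Fuglede modulus, \emph{Int. Math. Res. Not.} (2010).
\bibitem{He} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.
\bibitem{KMS} K. Kavvadias, J. Miller and L. Schoug, Conformal removability of non-simple Schramm--Loewner evolutions, arXiv:2302.10857.
\bibitem{KL} S. Keith and T. Laakso, Conformal Assouad dimension and modulus, \emph{Geom. Funct. Anal.} 14 (2004).
\bibitem{Kin} K. Kinneberg, Conformal dimension and boundaries of planar domains, \emph{Trans. Amer. Math. Soc.} 369 (2017).
\bibitem{LZ} H. Liu and Z. Zhuang, Schramm--Loewner evolution contains a topological Sierpi\'nski carpet when $\kappa$ is close to $8$, arXiv:2506.09609.
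\bibitem{MQ} J. Miller and W. Qian, The geodesics in Liouville quantum gravity are not Schramm--Loewner evolutions, \emph{Probab. Theory Related Fields} 177 (2020).
\bibitem{IG3} J. Miller and S. Sheffield, Imaginary geometry III: reversibility of $\SLE_\kappa$ for $\kappa\in(4,8)$, \emph{Ann. of Math.} 184 (2016).
\bibitem{IG4} J. Miller and S. Sheffield, Imaginary geometry IV: interior rays, whole-plane reversibility, and space-filling trees, \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem{MT1} J. Miller and Y. Tian, The conformal dimension of the Brownian sphere is two, arXiv:2603.24473.
\bibitem{MT2} J. Miller and Y. Tian, The conformal dimension of the Brownian tree is one, arXiv:2604.25769.
\bibitem{MW} J. Miller and H. Wu, Intersections of SLE paths: the double and cut point dimension of SLE, \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{Pansu} P. Pansu, Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 14 (1989).
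\bibitem{RS} S. Rohde and O. Schramm, Basic properties of SLE, \emph{Ann. of Math.} 161 (2005).
\bibitem{RSu} E. Rossi and V. Suomala, Fractal percolation and quasisymmetric mappings, \emph{Int. Math. Res. Not.} (2021).
\bibitem{Ty} J. T. Tyson, Sets of minimal Hausdorff dimension for quasiconformal maps, \emph{Proc. Amer. Math. Soc.} 128 (2000).
\bibitem{Wh} G. T. Whyburn, \emph{Analytic Topology}, Amer. Math. Soc., 1942.
\end{thebibliography}

\end{document}
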